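\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\g}{\mathfrak g}
\newcommand{\st}{\mathfrak{st}}
\newcommand{\LG}[1]{{}^L#1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}

\title[Functorial Transfer for the Triality Forms of $D_4$]{Functorial Transfer of the Discrete Spectrum of the Triality Forms of $D_4$}
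\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a cubic field extension of a number field $F$, with Galois closure $L$, and let $G$ be any adjoint group of type $D_4$ attached to $E$. We prove that every discrete automorphic representation of $G$ has a weak functorial transfer to $GL_8$ over $L$. No genericity or local hypothesis is imposed. We deduce that the discrete spectrum splits into six types, indexed by the triality-stable nilpotent orbits, and we describe the transfers of the five non-tempered types. When $E/F$ is cyclic, we obtain the continuation and the functional equation of the standard $L$-function of degree $24$, locate its rightmost poles, and prove a descent theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Seg18}, Segal computed the residues of the Heisenberg Eisenstein series on $Spin_8^E$, the quasi-split form of $Spin_8$ attached to an \'etale cubic algebra $E$ over a number field $F$. That work and \cite{Seg16} serve a larger aim, pursued there for $G_2$: to identify automorphic representations as functorial lifts, and to read the type of the lift from the poles of a standard $L$-function.

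This paper takes up that aim for the forms of $Spin_8$ themselves. If $E$ is not a field, the group is of classical type, and the discrete spectrum of the corresponding orthogonal group is described by Arthur \cite{Art}. If $E$ is a field, one has a \emph{triality form}, and only parts of the spectrum have been understood. Lao \cite{Lao} determined the residual spectrum, and Gan and Savin \cite{GS} constructed a family of non-tempered Arthur packets. Labesse's base change \cite{Lab} applies to representations with Steinberg components at two places. A triality form is not a Levi factor of a larger absolutely simple group. As far as we know, even the meromorphic continuation of its standard $L$-function was open for general cuspidal representations.

Let $E$ be a cubic field with Galois closure $L$. We work with adjoint groups, since their dual group $Spin_8(\C)$ has representations of dimension $8$. The series of \cite{Seg18} are restrictions of series on the adjoint group. Let $G$ be any adjoint group of type $D_4$ attached to $E$, quasi-split or not, and let $\pi$ be a discrete automorphic representation of $G(\A_F)$. We show the following.
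\begin{itemize}
\item (Theorem \ref{Thm:Transfer}) $\pi$ has a weak transfer $\Pi$ to $GL_8(\A_L)$, and $\Pi$ is an orthogonal Arthur parameter. For cyclic $E$, this is weak functoriality for the standard map $\LG G\to\LG{(\Res_{E/F}GL_8)}$.
\item (Theorem \ref{Thm:Types}) The Arthur $SL_2$ of $\pi$ has one of the Jordan types
\[
(7,1),\quad(5,3),\quad(3^2,1^2),\quad(3,2^2,1),\quad(2^2,1^4),\quad(1^8).
\]
In the first five cases, $\Pi$ is built explicitly from Hecke characters and representations of $GL_2$. The residues of \cite{Seg18} at $s=\frac52,\frac32,\frac12$ have the first three types.
\item (Corollary \ref{Cor:L}) For cyclic $E$, the standard $L$-function of $\pi$ is meromorphic and satisfies a functional equation. The position of its rightmost pole is governed by the type of $\pi$.
\item (Corollary \ref{Cor:Ram}) For totally real $E$, cohomological representations of sufficiently regular weight are tempered at almost all places.
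\item (Theorem \ref{Thm:Descent}) For cyclic $E$, the cuspidal transfers without quadratic self-twists are characterized by Galois invariance.
\end{itemize}

Two limitations should be stated. When $E/F$ is not Galois, one expects a transfer to $GL_8$ over $E$, and we obtain it only over $L$. Also, we do not construct local packets or prove a multiplicity formula.

The proof removes triality by base change, comparing the stable trace formula of $G$ with a twisted one. Stable distributions are not positive, and the term attached to $G$ might be cancelled by other endoscopic terms. We show that all the other terms come from groups built from $SL_2$, $SL_3$ and tori, and for these we construct the transfer to $GL_8$ directly. A counterexample would therefore contribute only to the principal terms, where positivity is available.

The comparison of principal terms is Labesse's stable base change \cite{Lab}. The use of induction and positivity to obtain a weak transfer follows Arthur \cite{Art} and Shin \cite{Shin}. Triality as an \emph{automorphism of the split group} has recently been used in \cite{CG,Gan,Tak,DPW}, with applications to $GL_3$ and $G_2$. Here it enters through the Galois action.

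We rely on the stabilization of the twisted trace formula \cite{MW} and on Arthur's classification for $SO_8$. The last inputs needed for these are proved in the preprints \cite{HD} and \cite{AGIKMS}, and our results depend on them.

The paper is organized in the following way:
\begin{itemize}
\item Section \ref{Sec:Background} fixes notation and states the results we quote.
\item Section \ref{Sec:Groups} determines the ordinary and twisted endoscopic data.
\item Section \ref{Sec:Local} constructs matching test functions.
\item Section \ref{Sec:Transfer} proves the transfer, which is recorded in Theorem \ref{Thm:Transfer}.
\item Section \ref{Sec:Types} derives the six types and the applications.
\item Section \ref{Sec:Descent} treats descent.
\end{itemize}

\section{Background Theory}\label{Sec:Background}

\subsection{Notation}
Let $X$ be a connected reductive group over $F$, with $L$-group $\LG X=\wh X\rtimes W_F$. An \emph{eigensystem} $c$ of $X$ consists of an infinitesimal character $c_\infty$ and of semisimple $\wh X$-conjugacy classes $c_v\subset\wh X\rtimes\mathrm{Frob}_v$, for $v$ outside a finite set. Unless this set has been fixed, we identify eigensystems which have the same $c_\infty$ and agree almost everywhere. An automorphic representation $\pi$ has an eigensystem $c(\pi)$.

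We regard $c_\infty$ as the exponent of a Langlands parameter on $\C^\times$. Then an $L$-homomorphism $\xi$ carries $c$ to an eigensystem $\xi(c)$, and restriction to a finite extension $K$ gives an eigensystem $c_K$ of $X_K$.

We say that $c$ \emph{comes from} a Levi subgroup $M$ if it is the image, under $\LG M\subset\LG X$, of the eigensystem of a unitary representation in the discrete spectrum of $M$. Let $\cA(X)$ be the set of eigensystems which come from some Levi subgroup, $X$ included.

\begin{Lem}\label{Lem:Central}
Let $j:X_1\to X_2$ induce a central isogeny of derived groups. Then $\LG j(\cA(X_2))\subset\cA(X_1)$, with equality if $j$ is injective.
\end{Lem}

This is \cite[\S5]{LS}, applied to each Levi subgroup. The result is stated there for cusp forms. Its proof expresses the $L^2$-space of $X_2$ as induced from a normal subgroup with compact abelian quotient, and applies without change to the discrete spectrum; see also \cite[\S5]{Xu}.

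\subsection{General Linear and Orthogonal Groups}
For a unitary cuspidal representation $\tau$ of $GL_m$, put
\[
\tau[d]=\tau|\cdot|^{\frac{d-1}2}\boxplus\tau|\cdot|^{\frac{d-3}2}\boxplus\dots\boxplus\tau|\cdot|^{\frac{1-d}2}.
\]
An \emph{Arthur parameter} is a sum $\boxplus_i\tau_i[d_i]$. A self-dual $\tau$ is called orthogonal or symplectic according as its symmetric square or exterior square $L$-function has a pole at $s=1$. An Arthur parameter is \emph{orthogonal} if it is a sum of terms of the following kinds:
\begin{itemize}
\item $\tau[d]$ with $\tau$ orthogonal and $d$ odd;
\item $\tau[d]$ with $\tau$ symplectic and $d$ even;
\item $\tau[d]\boxplus\tau^\vee[d]$.
\end{itemize}
We use these results, all of which respect infinitesimal characters.
\begin{enumerate}
\item[(F1)] $\cA(GL_n)$ is the set of eigensystems of Arthur parameters \cite{MW89}. A parameter is determined by its eigensystem, and the Satake eigenvalues $a$ of a unitary cuspidal representation satisfy $q_v^{-1/2}<|a|<q_v^{1/2}$ \cite{JS}.
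\item[(F2)] Cyclic base change and cyclic automorphic induction exist for general linear groups and preserve Arthur parameters \cite{AC}.
\item[(F3)] The tensor product $\tau_1\boxtimes\tau_2$ of two unitary cuspidal representations of $GL_2$ is an isobaric sum of unitary cuspidal representations \cite{Ram}.
\item[(F4)] For the split group $SO_8$, the standard representation carries $\cA(SO_8)$ to orthogonal Arthur parameters. A representation whose parameter is cuspidal has multiplicity at most two in the discrete spectrum \cite[Theorem 1.5.2]{Art}, \cite[\S7]{AG}.
\end{enumerate}

\subsection{The Stable Trace Formula}
Let $\wt X$ be either $X$ or a twisted space $X\rtimes\theta$. Fix a sufficiently large finite set of places $S$ and an eigensystem $c$ outside $S$. Let $I_c^{\wt X}$ be the $c$-component of the discrete part of the trace formula, a distribution on $\wt X(F_S)$. It is a combination of traces on representations unitarily induced from the discrete spectra of Levi subgroups. Hence:
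\begin{enumerate}
\item[(T1)] If $I_c^{\wt X}\neq0$, then $c\in\cA(X)$.
\item[(T2)] If $c$ does not come from a proper Levi subgroup, then $I_c^{\wt X}(f)$ is the trace of $f$ on the part of the discrete spectrum of $X$ with eigensystem $c$.
\end{enumerate}

For each elliptic endoscopic datum $(J,\cJ,s)$ of $\wt X$, choose a $z$-extension $J'$ of $J$ and a unitary $L$-embedding $\xi':\cJ\to\LG{J'}$ \cite[\S2.2]{KS}. The stabilization \cite[Chapter X]{MW}, \cite{HD} is the identity
\begin{equation}\label{Eq:Stab}
I_c^{\wt X}(f)=\sum_{(J,\cJ,s)}\iota(\wt X,J)\sum_{c'\mapsto c}S^{J'}_{c'}(f^{J'}).
\end{equation}
The outer sum is over the elliptic data unramified outside $S$, and $\iota(\wt X,J)>0$. The inner sum is over the eigensystems of $J'$ which lie in $\xi'(\cJ)$ and map to $c$. The $S^{J'}_{c'}$ are stable distributions, and $f^{J'}$ is the transfer of $f$. If $\wt X=X$ is quasi-split, the principal term is $S_c^X(f)$, and \eqref{Eq:Stab} defines it.

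At real places we extend $f$ by zero to the other components of the $K$-space used in \cite{MW}. Since $c_\infty$ is fixed, for a given finite component of $f$ both sides are finite combinations of characters in the Archimedean variable. By spectral transfer \cite[Chapter IV]{MW}, the identity therefore holds for all $f\in C_c^\infty$, whether or not $f$ is finite under a maximal compact subgroup.

\section{The Triality Groups and Their Endoscopic Data}\label{Sec:Groups}

\subsection{The Quasi-Split Forms}
From now on $E/F$ is a cubic field extension and $L$ is its Galois closure. The group $\Gamma=\Gal(L/F)$ is $\Z/3$ or $S_3$. Let $G_E$ be the adjoint group of $Spin_8^E$. Every adjoint group of type ${}^3D_4$ or ${}^6D_4$ is an inner form of some $G_E$. Until Subsection \ref{Subsec:Inner} we write $G=G_E$.

We have $\wh G=Spin_8(\C)$ and $G_L=PGSO_8$. Number the simple roots of $\wh G$ so that $\alpha_2$ is the branch node, and let $\alpha_0$ be the lowest root. Then $\Gamma$ fixes $\alpha_0$ and $\alpha_2$, and permutes $\alpha_1,\alpha_3,\alpha_4$ transitively.

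Let $r=r_1,r_2,r_3$ be the $8$-dimensional irreducible representations of $\wh G$, and fix $\sigma\in\Gamma$ of order $3$. For an eigensystem $c$ of $G$, the three eigensystems $r_i(c_L)$ of $GL_8$ over $L$ are permuted by $\sigma$.

We use the following remark. If a finite Galois module $A$ is split by $L$, then $\ker^1(F,A)=0$. Indeed, by Chebotarev's theorem a locally trivial class is inflated from $\Gamma$ and dies on every cyclic subgroup, and the Sylow subgroups of $\Gamma$ are cyclic.

\subsection{Ordinary Endoscopic Data}

\begin{Lem}\label{Lem:Data}
The group $G$ has three elliptic endoscopic data $(J_i,\cJ_i,t_i)$. In each, $t_i$ is fixed by $\Gamma$ and $\cJ_i=\wh J_i\rtimes W_F=\LG{J_i}$. They are:
\begin{enumerate}
\item $t_1=1$ and $J_1=G$;
\item $\wh J_2=SL_2^4/\mu_2$, with $\mu_2$ diagonal and simple roots $\alpha_0,\alpha_1,\alpha_3,\alpha_4$;
\item $\wh J_3$ is the Levi subgroup of type $A_2$ with simple roots $\alpha_0,\alpha_2$.
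\end{enumerate}
\end{Lem}

\begin{proof}
Let $(J,\cJ,t)$ be elliptic. Since $\ker^1(F,Z(\wh G))=0$, we may assume that $\cJ$ centralizes $t$. Semisimple centralizers in $\wh G$ are connected. So $\cJ$ is the centralizer of $t$ in $\LG G$, and the class of $t$ is $\Gamma$-stable. By ellipticity $t$ has finite order. It is thus conjugate to $\exp(2\pi ix)$ for a unique $x$ in the closed fundamental alcove, and $x$ is fixed by $\Gamma$.

The simple roots of $\wh J$ are the nodes of the affine diagram whose affine roots vanish at $x$. The datum is elliptic exactly when the remaining nodes form a single $\Gamma$-orbit. The orbits are $\{\alpha_0\}$, $\{\alpha_2\}$ and $\{\alpha_1,\alpha_3,\alpha_4\}$, which gives the list. The root space of $\alpha_0$ lies in the fixed subalgebra $\g_2$. Hence $\Gamma$ preserves a pinning of $\wh J_i$, and $\cJ_i=\LG{J_i}$.
\end{proof}

The groups $J_2$ and $J_3$ split over $L$. The $L$-group of each proper standard Levi subgroup of $G$ is a standard Levi subgroup of $\LG{J_2}$ or $\LG{J_3}$. The restrictions of $r$ are:
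\begin{itemize}
\item to $\wh J_2$, a sum of two orthogonal representations, each the tensor product of the standard representations of two of the factors $SL_2$;
\item to $\wh J_3$, a sum $\rho\oplus\rho^\vee$, where $\rho$ is the sum of a character and an irreducible representation of dimension $3$.
\end{itemize}

\subsection{Twisted Endoscopic Data}
Let $K=L$ if $\Gamma=\Z/3$, and let $K$ be the quadratic subfield of $L$ if $\Gamma=S_3$. Thus $K/F$ is cyclic of prime degree $\ell$. Put $R=\Res_{K/F}G_K$. Let $\theta$ be the automorphism of $R$ given by a generator of $\Gal(K/F)$, and let $\wt R=R\rtimes\theta$.

Then $\wh R=\wh G^\ell$, and $\hat\theta$ is a cyclic shift. An element of $W_F$ acts on $\wh R$ by its action on $\wh G$, composed with a power of $\hat\theta$ which is trivial on $W_K$. We identify eigensystems of $R$ and of $G_K$ through the first coordinate.

\begin{Lem}\label{Lem:TwData}
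The space $\wt R$ has three elliptic endoscopic data $(J_i,\wt\cJ_i,s_i)$, where $s_i=(t_i,1,\dots,1)\hat\theta$. The first is $\LG G$ embedded diagonally, and it induces $c\mapsto c_K$. For each $i$, the first coordinate identifies the part of $\wt\cJ_i$ over $W_L$ with $\wh J_i\times W_L\subset\wh G\times W_L$.
\end{Lem}

\begin{proof}
Let $(J,\cJ,s)$ be a datum, with $s\in\wh R\hat\theta$. We have $\ker^1(F,Z(\wh R))=\ker^1(K,Z(\wh G))=0$, so we may assume that $\cJ$ centralizes $s$. After conjugation, $s=(t,1,\dots,1)\hat\theta$, and the class of $t$ determines that of $s$. The centralizer of $s$ in $\wh R$ is the diagonal copy of the centralizer of $t$, which is connected. So $\cJ$ is the centralizer of $s$ in $\LG R$.

Let $h\in\cJ$ lie over $w\in W_F$. Multiply $h$ by the power of $s$ which cancels its shift. This does not change its action on $\wh J$, and the first coordinate of the product is an element of $\LG G$ over $w$ which centralizes $t$. Hence the class of $t$ is $\Gamma$-stable, and $J$ is the ordinary endoscopic group attached to $t$. Conversely, a $\Gamma$-stable class of $t$ gives a $W_F$-stable class of $s$, and so a datum. Ellipticity has the same meaning in both settings.

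Now Lemma \ref{Lem:Data} gives the list. Over $W_L$ there is no shift and no action on $\wh G$, which gives the last assertion.
\end{proof}

\subsection{The Groups $J_2$ and $J_3$}\label{Subsec:Aux}
We fix convenient $z$-extensions. Put
\[
J_2^\flat=GL_2\times\Res_{E/F}GL_2,\qquad J_3^\flat=GL_3.
\]
For $J=J_2$ or $J_3$, the groups $J$ and $J^\flat$ have the same adjoint group $J_{ad}$. Let $J'=J\times_{J_{ad}}J^\flat$.

The kernel of $J'\to J$ is the induced torus $Z(J^\flat)$. The isogeny $J'_{der}\to J^\flat_{der}$ has simply connected target, so it is an isomorphism. Thus $J'$ is a $z$-extension of $J$, split by $L$. With $D=J'/J'_{der}$, we have an embedding
\begin{equation}\label{Eq:Embed}
J'\hookrightarrow J^\flat\times D
\end{equation}
which identifies the derived groups.

\begin{Lem}\label{Lem:Tori}
Every proper elliptic endoscopic group of $J'$ is a torus. The group $W_L$ acts on its dual through an abelian subgroup of the Weyl group of $\wh J$.
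\end{Lem}

\begin{proof}
The endoscopic data of $J'$ correspond to those of $J$. Let $(H,\mathcal H,s)$ be a proper elliptic datum of $J$.

Suppose $J=J_3$. Then $W_F$ acts on the root system $A_2$ through its Weyl group. If $\wh H$ had type $A_1$, then $W_F$ would fix the line orthogonal to its root, contrary to ellipticity. So $H$ is a torus. The action preserves the image of $s$ in $PGL_3(\C)$. This image is regular, so its stabilizer in the Weyl group is cyclic.

Suppose $J=J_2$. Its Weyl group is abelian, so we need only show that $H$ is a torus. Since $\ker^1(F,Z(\wh J))=0$, we may assume that $\mathcal H$ centralizes $s$. Lift $s$ to $\tilde s=(x_0,x_1,x_3,x_4)\in SL_2(\C)^4$. Each $h\in\mathcal H$ multiplies $\tilde s$ by a diagonal sign $\epsilon(h)$. The $j$-th factor lies in $\wh H$ exactly when $x_j=\pm1$, and the set of such $j$ is $\Gamma$-stable.

Assume that $H$ is not a torus. Then this set is $\{0\}$ or $\{1,3,4\}$. In the first case $h$ fixes $x_0$, and in the second it fixes the sign $x_1x_3x_4$. In both cases $\epsilon(h)=1$.

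The remaining indices form one $\Gamma$-orbit. For these we may write $x_j=\beta_j(a)$, with a common $a\neq\pm1$ and $\beta_j=\pm\alpha_j^\vee$. Since $\mathcal H$ fixes $\tilde s$ and $a\neq a^{-1}$, it permutes the $\beta_j$. Their sum is a non-zero Galois-invariant central cocharacter of $\wh H$. This contradicts ellipticity.
\end{proof}

\section{Local Matching of Test Functions}\label{Sec:Local}

For the principal datum of $\wt R$ the transfer factor is constant. Up to a non-zero constant, the transfer of $\tilde f\in C_c^\infty(\wt R(F_v))$ is therefore characterized as follows. Its stable orbital integral at a strongly regular $\gamma\in G(F_v)$ is the sum of the orbital integrals of $\tilde f$ over the classes $\delta\theta$ such that $(\delta\theta)^\ell$ is geometrically conjugate to $\gamma$ \cite[Chapter 3]{Lab}.

We need the following instance of Harish-Chandra descent. It holds at every place, including real places which become complex in $K$.

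\begin{Lem}\label{Lem:Match}
There is a neighborhood $U_v$ of $1$ in $G(F_v)$ such that every $f\in C_c^\infty(U_v)$ is the transfer of some $\tilde f\in C_c^\infty(\wt R(F_v))$.
\end{Lem}

\begin{proof}
Let $\Omega$ be the set of elements $\exp Y$, where $Y\in\mathrm{Lie}\,G(F_v)$ and all eigenvalues of $\mathrm{ad}\,Y$ have absolute value less than a small $\varepsilon$. This set is open and invariant under conjugation. The $\ell$-th power map is an equivariant isomorphism from $\Omega$ onto an open neighborhood $U_v$ of $1$. The same construction applies in $R(F_v)$. Consider
\[
\Phi:R(F_v)\times^{G(F_v)}\Omega\to\wt R(F_v),\qquad(g,x)\mapsto g\,x\theta\,g^{-1}.
\]
For $x\in\Omega$, the operator $1-\Ad(x)\theta$ is invertible on $\mathrm{Lie}\,R/\mathrm{Lie}\,G$. So $\Phi$ is a local isomorphism.

The map $\Phi$ is also injective. If $g\,x\theta\,g^{-1}=y\theta$ with $x,y\in\Omega$, then $gx^\ell g^{-1}=y^\ell$. Taking logarithms gives $gxg^{-1}=y$. Hence $g$ commutes with $\theta$, that is, $g\in G(F_v)$.

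Choose $\beta\in C_c^\infty(R(F_v))$ of integral $1$. Define $\tilde f$ to be zero off the image of $\Phi$, and put
\[
\tilde f(g\,x\theta\,g^{-1})=\int_{G(F_v)}\beta(gh)\,f(h^{-1}x^\ell h)\,dh.
\]
This function is smooth and compactly supported. If $x^\ell$ is strongly regular, then $x\theta$ and $x^\ell$ have the same centralizer. By Fubini's theorem, the orbital integral of $\tilde f$ at $x\theta$ equals that of $f$ at $x^\ell$.

The injectivity of $\Phi$ shows that $x\theta\mapsto x^\ell$ is a bijection from the $R(F_v)$-classes in its image onto the $G(F_v)$-classes in $U_v$. Summing over a stable class gives the required identity. The Weyl discriminants of $x\theta$ and $x^\ell$ differ by the constant $|\ell|_v^4$, so normalizations only rescale $\tilde f$.
\end{proof}

\section{The Transfer to $GL_8$}\label{Sec:Transfer}

Call an eigensystem $e$ of $G_L$ \emph{decomposable} if $r(e)$ is the eigensystem of an orthogonal Arthur parameter with at least two summands.

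\subsection{The Proper Endoscopic Groups}
Let $J=J_i$ with $i=2$ or $3$, and let $\cJ$ be $\cJ_i$ or $\wt\cJ_i$. The part of $\cJ$ over $W_L$ is $\wh J\times W_L$. We have $\wh{J'}=\wh J\cdot Z(\wh{J'})$, and $W_L$ acts trivially on this group. Hence
\[
\xi'(h,w)=(h\,z(w),w)\qquad(h\in\wh J,\ w\in W_L)
\]
for a bounded homomorphism $z:W_L\to Z(\wh{J'})$.

Let $c'$ be an eigensystem of $J'$ lying in $\xi'(\cJ)$. Then $e=z^{-1}c'_L$ takes values in $\wh J\subset\wh G$. It is the restriction to $L$ of the image of $c'$ in $\LG G$ or $\LG R$.

\begin{Prop}\label{Prop:Small}
If $c'\in\cA(J')$ or $S^{J'}_{c'}\neq0$, then $e$ is decomposable.
\end{Prop}

\begin{proof}
\emph{Case 1: $c'\in\cA(J')$.} By \eqref{Eq:Embed} and Lemma \ref{Lem:Central}, $c'$ is the image of an element of $\cA(J^\flat\times D)$. Apply (F2) along $L/F$ and $L/E$. We find that $c'_L$ is the image of a unitary character of $D(\A_L)$ together with four Arthur parameters of $GL_2$ over $L$ if $J=J_2$, or one Arthur parameter $\psi$ of $GL_3$ over $L$ if $J=J_3$.

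Let $\rho$ be an irreducible constituent of $r|_{\wh J}$. Extending its highest weight, we extend $\rho$ to a representation $\rho'$ of $\wh{J'}$. Then $\rho(e)$ is the twist of $\rho'(c'_L)$ by the unitary Hecke character $\rho'\circ z^{-1}$. The pullback of $\rho'$ to $\wh{J^\flat}\times\wh D$ is determined, up to a character, by its restriction to the derived group.

For $J=J_3$, it follows that each $\rho(e)$ is a unitary Hecke character or a unitary twist of $\psi$ or $\psi^\vee$. Thus $r(e)=\psi_1\boxplus\psi_1^\vee$ for an Arthur parameter $\psi_1$ of $GL_4$, and $e$ is decomposable.

For $J=J_2$, each of the two $\rho(e)$ has the form $\psi_1\otimes\psi_2$, where $\psi_1,\psi_2$ are Arthur parameters of $GL_2$. The group $\wh J$ preserves the tensor product of the two symplectic forms, so the central characters satisfy $\omega_1\omega_2=1$. We check that $\psi_1\otimes\psi_2$ is an orthogonal Arthur parameter. Up to symmetry there are four cases.
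\begin{itemize}
\item If $\psi_1=\mu\boxplus\mu'$, it is $\mu\psi_2\boxplus(\mu\psi_2)^\vee$.
\item If $\psi_1=\mu[2]$ and $\psi_2$ is cuspidal, it is $(\mu\psi_2)[2]$. Here $\mu\psi_2$ has trivial central character, so it is symplectic.
\item If $\psi_1=\mu[2]$ and $\psi_2=\mu'[2]$, it is $(\mu\mu')[3]\boxplus\mu\mu'$, and $(\mu\mu')^2=1$.
\item If both are cuspidal, it is a self-dual sum of unitary cuspidal representations, by (F3). Its partial exterior square $L$-function is $L^S(s,\psi_1,\Ad)L^S(s,\psi_2,\Ad)$, which is holomorphic at $s=1$. Exterior square and Rankin--Selberg $L$-functions do not vanish at $s=1$. So there is no symplectic summand and no dual pair of summands, and all summands are orthogonal.
\end{itemize}
Hence $e$ is decomposable.

\emph{Case 2: $S^{J'}_{c'}\neq0$ and $c'\notin\cA(J')$.} By (T1) and \eqref{Eq:Stab} for $J'$, the eigensystem $c'$ comes from a proper elliptic endoscopic group of $J'$. This group is a torus, by Lemma \ref{Lem:Tori}. By the Langlands correspondence for tori \cite{Lan}, $c'$ is the eigensystem of a bounded parameter $\phi:W_F\to\LG{J'}$.

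The homomorphism $\phi_L=z^{-1}\phi|_{W_L}$ has eigensystem $e$. Its image in the torus $\wh{J'}/\wh J$ is trivial at almost all places, and hence trivial. So $\phi_L$ takes values in $\wh J$, and $r\circ\phi_L$ is a reducible, unitary, orthogonal representation of $W_L$.

By Lemma \ref{Lem:Tori}, the image of $\phi_L$ is an extension of a finite abelian group by an abelian group. Each irreducible constituent of $r\circ\phi_L$ is therefore induced from a Hecke character of an abelian extension of $L$. By (F2) it corresponds to a unitary cuspidal representation, which is orthogonal if the constituent is. An orthogonal representation is a sum of irreducible orthogonal ones and of dual pairs. Hence $e$ is decomposable.
\end{proof}

\begin{Cor}\label{Cor:Levi}
If an eigensystem $c$ of $G$ comes from a proper Levi subgroup, then $c_L$ is decomposable.
\end{Cor}

\begin{proof}
It is the image of an element of $\cA(J)$, for $J=J_2$ or $J_3$. Pull this element back to $J'$, and apply Proposition \ref{Prop:Small} with $\xi'$ the natural embedding.
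\end{proof}

\subsection{The Principal Terms}

\begin{Prop}\label{Prop:Main}
Let $c\in\cA(G)$, and suppose that $c_L$ is not decomposable. Then $I^{\wt R}_{c_K}\neq0$ for all large $S$. In particular, $c_K\in\cA(G_K)$.
\end{Prop}

\begin{proof}
By Corollary \ref{Cor:Levi}, $c=c(\pi)$ for a discrete representation $\pi$. Take $S$ so large that $\pi$ is spherical outside $S$. Let $\mathcal C$ be the set of eigensystems $b$ of $G$ outside $S$ with $b_K=c_K$. Every $b\in\mathcal C$ satisfies $b_L=c_L$.

By Proposition \ref{Prop:Small}, the data $J_2$ and $J_3$ contribute nothing to \eqref{Eq:Stab} for $G$ and $b\in\mathcal C$. By Corollary \ref{Cor:Levi}, (T2) applies to $b$. Thus
\begin{equation}\label{Eq:Positive}
S_b^G(f)=I_b^G(f)=\sum_{c(\pi')=b}m(\pi')\tr\pi'_S(f),
\end{equation}
where $\pi'$ runs over discrete representations spherical outside $S$, and $m(\pi')$ is the multiplicity.

By Proposition \ref{Prop:Small} again, the two proper data of $\wt R$ contribute nothing to \eqref{Eq:Stab} for $\wt R$ and $c_K$. If $f$ is a transfer of $\tilde f$, we obtain
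\begin{equation}\label{Eq:Compare}
I^{\wt R}_{c_K}(\tilde f)=\iota(\wt R,G)\sum_{b\in\mathcal C}\ \sum_{c(\pi')=b}m(\pi')\tr\pi'_S(f).
\end{equation}

For $v\in S$, choose $h_v\in C_c^\infty(G(F_v))$ with $\pi_v(h_v)\neq0$, of such small support that $f_v=h_v*h_v^*$ is supported in $U_v$. An approximate identity will do. By Lemma \ref{Lem:Match}, $f=\otimes_vf_v$ is the transfer of some $\tilde f$. Every term on the right of \eqref{Eq:Compare} is non-negative, and the term of $\pi$ is positive. So $I^{\wt R}_{c_K}\neq0$. The last assertion follows from (T1).
\end{proof}

\subsection{Inner Forms}\label{Subsec:Inner}

\begin{Lem}\label{Lem:Inner}
Let $G$ be an inner form of $G_E$, and let $c\in\cA(G)$. Then $c\in\cA(G_E)$ or $c_L$ is decomposable.
\end{Lem}

\begin{proof}
Suppose first that $c$ comes from a proper Levi subgroup $M$, and let $M^*\subset G_E$ be its quasi-split form. All simple factors of $M$ have type $A_1$. Form $M'=M\times_{M_{ad}}M^\flat$ as in Subsection \ref{Subsec:Aux}, with $M^\flat$ trivial or the multiplicative group of a quaternion algebra over $F$ or $E$.

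Apply Lemma \ref{Lem:Central} to the analogue of \eqref{Eq:Embed}, and use the Jacquet--Langlands correspondence for $M^\flat$. This shows that the eigensystem is in $\cA$ of the quasi-split form of $M'$. The central character is trivial on the induced torus $Z(M^\flat)$, since it is so at almost all places. Hence the eigensystem is in $\cA(M^*)$, and $c\in\cA(G_E)$.

Otherwise $I_c^G\neq0$, by (T2). Suppose that $c_L$ is not decomposable. By Proposition \ref{Prop:Small}, the formula \eqref{Eq:Stab} for $G$ gives $S_c^{G_E}\neq0$, and the same formula for $G_E$ gives $I_c^{G_E}=S_c^{G_E}$. Now use (T1).
\end{proof}

\subsection{Summary}
Putting these steps together gives the main theorem.

\begin{Thm}\label{Thm:Transfer}
Let $G$ be an inner form of $G_E$, and let $\pi$ be a discrete automorphic representation of $G(\A_F)$. There is a unique orthogonal Arthur parameter $\Pi=\boxplus_i\tau_i[d_i]$ of $GL_8(\A_L)$ with
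\[
c(\Pi)=r(c(\pi)_L).
\]
\end{Thm}

\begin{proof}
Put $c=c(\pi)$. If $c_L$ is decomposable there is nothing to prove, so assume that it is not. Lemma \ref{Lem:Inner} gives $c\in\cA(G_E)$. Proposition \ref{Prop:Main} then gives $c_K\in\cA((G_E)_K)$.

If $K\neq L$, then $(G_E)_K$ is the quasi-split group attached to the cyclic cubic extension $L/K$, and we apply Proposition \ref{Prop:Main} once more, over $K$. In either case $c_L\in\cA(PGSO_8)$.

The map $r:Spin_8(\C)\to SO_8(\C)$ is dual to an isogeny $SO_8\to PGSO_8$. By Lemma \ref{Lem:Central}, $r(c_L)\in\cA(SO_8)$. Existence now follows from (F4), and uniqueness from (F1).
\end{proof}

\section{The Types of the Discrete Spectrum}\label{Sec:Types}

Keep $G$, $\pi$ and $\Pi$ as in Theorem \ref{Thm:Transfer}, and put $e=c(\pi)_L$. Write $\Pi=\boxplus_d\Pi_d[d]$, where each $\Pi_d$ is a sum of unitary cuspidal representations. The \emph{type} of $\pi$ is the partition $\lambda$ of $8$ in which $d$ occurs with multiplicity equal to the degree of $\Pi_d$. The eigensystems $r_i(e)$ are those of $\Pi$, $\Pi^\sigma$ and $\Pi^{\sigma^2}$, and these three parameters give the same partition.

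\subsection{The Arthur $SL_2$}
Let $\mathrm{Sym}^{d-1}$ be the $d$-dimensional irreducible representation of $SL_2(\C)$.

\begin{Prop}\label{Prop:SL2}
For almost all places $w$ of $L$, there is a homomorphism $\varphi:SL_2(\C)\to\wh G$ and a factorization
\[
e_w=x^0\,\varphi\big(\diag(q_w^{1/2},q_w^{-1/2})\big),
\]
with $x^0$ centralizing $\varphi$, which has the following properties. For each $i$, the representation $r_i\circ\varphi$ has Jordan type $\lambda$. On the multiplicity space of $\mathrm{Sym}^{d-1}$ in it, $x^0$ acts by the Satake parameter at $w$ of the corresponding Galois conjugate of $\Pi_d$.
\end{Prop}

\begin{proof}
Write $x=e_w$ and $q=q_w$, and fix $i$. Since $\Pi$ is orthogonal, the Satake parameters of $\Pi_d$ lie in an orthogonal group for odd $d$ and in a symplectic group for even $d$. Semisimple classes of $O_8(\C)$ are determined by their eigenvalues. So there is a factorization
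\[
x=x_i^0\,\varphi_i\big(\diag(q^{1/2},q^{-1/2})\big)
\]
with the stated properties for the one representation $r_i$. We must show that a single factorization serves for all three.

Let $\g=\mathrm{Lie}\,\wh G$, and let $\g(a)$ be the $a$-eigenspace of $\Ad(x)$. Put $n_i=d\varphi_i\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in\g(q)$. By (F1), the eigenvalues of $\Ad(x_i^0)$ on $\g=\wedge^2r_i$ have absolute value less than $q$.

The quotient $\g/[n_i,\g]$ is spanned by lowest weight vectors of $\varphi_i$, whose weights are non-positive. So the eigenvalues of $\Ad(x)$ on this quotient also have absolute value less than $q$. Hence $\g(q)=[n_i,\g(1)]$. This means that the orbit of $n_i$ under the centralizer $Z_{\wh G}(x)$ is open in $\g(q)$.

A vector space has at most one open orbit, so $n_1,n_2,n_3$ are conjugate under $Z_{\wh G}(x)$. By the graded Jacobson--Morozov theorem, so are $\varphi_1,\varphi_2,\varphi_3$. We may therefore take them equal, and then the $x_i^0$ are equal as well.
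\end{proof}

\subsection{Summary}
The resulting classification is as follows.

\begin{Thm}\label{Thm:Types}
The type and the transfer of $\pi$ are given by one row of the table
\[
\begin{array}{c|l}
\lambda&\Pi\\ \hline
(7,1)&\chi[7]\boxplus\chi\\
(5,3)&\chi[5]\boxplus\chi[3]\\
(3^2,1^2)&\rho[3]\boxplus\rho'\\
(3,2^2,1)&\chi[3]\boxplus\tau[2]\boxplus\chi\\
(2^2,1^4)&\tau[2]\boxplus(\tau^\sigma\boxtimes\tau^{\sigma^2})\\
(1^8)&\text{a sum of unitary cuspidal representations.}
\end{array}
\]
Here $\chi$ is a Hecke character of $L$ with $\chi^2=1$. The representations $\rho,\rho'$ are attached to homomorphisms $W_L\to O_2(\C)$ with the same determinant. The representation $\tau$ of $PGL_2(\A_L)$ is cuspidal or unitarily induced.

In the first five rows, $\pi_v$ is non-tempered for almost all $v$. In the last row, for almost all $w$ the eigenvalues $a$ of $r(e_w)$ satisfy $|a|\le q_w^{\frac12-\frac1{65}}$.
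\end{Thm}

\begin{proof}
The algebra $\mathfrak{so}_8$ has twelve nilpotent orbits \cite[Chapter 5]{CM}. Triality permutes the orbit $(3,1^5)$ and the two orbits $(2^4)$ cyclically. It does the same with $(5,1^3)$ and the two orbits $(4^2)$. None of these six has the same Jordan type in $r_1$, $r_2$ and $r_3$, so Proposition \ref{Prop:SL2} excludes them. The other six are those of the table.

The first four rows follow because $\Pi$ is orthogonal with trivial central character. For the third, recall that an orthogonal cuspidal representation of $GL_2$ is dihedral.

In the fifth row, $\varphi$ is a root homomorphism and its centralizer is $SL_2(\C)^3$. If $x^0=(x_1,x_2,x_3)$ and $\{i,j,k\}=\{1,2,3\}$, then
\[
r_i=(x_i\otimes\mathrm{Sym}^1)\oplus(x_j\otimes x_k).
\]
By Proposition \ref{Prop:SL2}, the $x_i$ are the Satake parameters of the three conjugates of $\tau=\Pi_2$. This identifies $\Pi_1$.

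If $\varphi$ is non-trivial, then $\Ad(e_w)$ has the eigenvalue $q_w$. Since $e_w$ is a power of the Satake parameter of $\pi_v$, the latter is not tempered. The final bound is that of \cite{LRS}, applied to the summands of $\Pi$.
\end{proof}

\subsection{Applications}
Suppose that $E/F$ is cyclic, so that $L=E$. The standard representation $\st$ of $\LG G$ is induced from $r$ and has dimension $24$. For a unitary Hecke character $\mu$ of $E$, let $L^S(s,\pi,\mu,\st)$ be the partial $L$-function of the representation induced from $r\otimes\mu$.

\begin{Cor}\label{Cor:L}
Let $E/F$ be cyclic and let $S$ be large.
\begin{enumerate}
\item We have
\[
L^S(s,\pi,\mu,\st)=\prod_i\prod_{j=1}^{d_i}L^S\big(s+\tfrac{d_i+1}2-j,\ \tau_i\otimes\mu\big).
\]
This function is meromorphic on $\C$ with finitely many poles. Completed by the local factors of the $\tau_i\otimes\mu$, it satisfies a functional equation under $s\mapsto1-s$ and $\mu\mapsto\mu^{-1}$.
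\item It has a pole in $\Real(s)>1$ for some $\mu$ if and only if $\Pi$ has a summand $\chi[d]$ with $d>1$ and $\chi$ a Hecke character. The largest real part of such a pole is then $4$, $3$, $2$, $2$ or $\frac32$, in the first five rows of the table respectively.
\item For type $(1^8)$, it has no zeros in $\Real(s)\ge1$, and it is entire unless $\Pi$ has a Hecke character as a summand.
\end{enumerate}
\end{Cor}

\begin{proof}
The formula follows from Theorem \ref{Thm:Transfer} and the inductivity of Euler factors. The $L$-function of a unitary cuspidal representation of $GL_m$ has a functional equation, is entire for $m>1$, and has no zeros in $\Real(s)\ge1$. This gives (1), (3) and the necessity in (2).

For the rest of (2), the table shows that if there is a summand $\chi[d]$ with $d>1$, then there is one for which $d$ is the largest part of $\lambda$. Take $\mu=\chi^{-1}$ and $s=\frac{d+1}2$. Every factor is evaluated in $\Real(s)\ge1$, and one of them has a pole. No factor has a pole further to the right, for any $\mu$.
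\end{proof}

The next corollary does not require $E/F$ to be Galois. Its hypothesis holds for cohomological representations whose highest weights avoid finitely many hyperplanes.

\begin{Cor}\label{Cor:Ram}
Let $E$ be totally real. Suppose that at each real place of $F$, and for $i=1,2,3$, the eight eigenvalues of $r_i$ on the infinitesimal character of $\pi$ are integers, any two of which differ by at least $2$. Then $\pi_v$ is tempered for almost all $v$.
\end{Cor}

\begin{proof}
The field $L$ is totally real. At each of its real places, the infinitesimal character of $\Pi$ is one of the given sets of integers. No two of them differ by $1$, so all $d_i=1$.

Each $\tau_i$ is unitary with real infinitesimal character, so $\tau_i^\vee\cong\overline{\tau_i}$ has the same infinitesimal character. The integers are distinct and $\Pi$ is self-dual, so $\tau_i^\vee\cong\tau_i$. Up to a twist by a power of $|\cdot|^{1/2}$, the representation $\tau_i$ is therefore regular algebraic and essentially self-dual. By \cite{Clo} it is tempered at its unramified places. Since $r$ has finite kernel, $e_w$ is a compact element for almost all $w$. The same then holds for the Satake parameter of $\pi_v$.
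\end{proof}

\section{Descent}\label{Sec:Descent}

In this section $E/F$ is cyclic and $G=G_E$, so $K=L=E$. We have $R(\A_F)=PGSO_8(\A_E)$. On this group, $\theta$ is the composite of a Galois automorphism and a triality automorphism.

\begin{Thm}\label{Thm:Descent}
Let $e$ be the eigensystem of a discrete representation of $PGSO_8(\A_E)$. Suppose that $r(e)=c(\Pi)$, where $\Pi$ is cuspidal and $\Pi\otimes\omega\not\cong\Pi$ for every non-trivial quadratic character $\omega$. The following are equivalent:
\begin{enumerate}
\item $e=c(\pi)_E$ for a discrete representation $\pi$ of $G(\A_F)$.
\item $e=c(\Sigma)$ for a discrete representation $\Sigma$ of $PGSO_8(\A_E)$ with $\Sigma\circ\theta\cong\Sigma$.
\end{enumerate}
\end{Thm}

\begin{proof}
Since $\Pi$ is cuspidal, $e$ is not decomposable and does not come from a proper Levi subgroup of $PGSO_8$. So (T2) applies to $I_e^{\wt R}$. Only $\theta$-invariant representations contribute to a twisted trace, so Proposition \ref{Prop:Main} shows that (1) implies (2).

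Assume (2). We first show that $m(\Sigma)\le2$. Let $j:SO_8\to PGSO_8$ be dual to $r$, and put
\[
B=PGSO_8(E)\cdot j(SO_8(\A_E)).
\]
The characters of $PGSO_8(\A_E)/B$ are the quadratic Hecke characters $\omega$, composed with the similitude factor. Twisting by $\omega$ multiplies $r_2(e)$ by $\omega$. Now $r_2(e)$ is the eigensystem of a Galois conjugate of $\Pi$, so $\Sigma\otimes\omega\not\cong\Sigma$ for $\omega\neq1$. By \cite[\S\S2.3, 5.1]{LS}, the restriction $\Sigma|_B$ is irreducible, and
\[
m(\Sigma)=\dim\Hom_B\big(\Sigma,\,L^2(PGSO_8(E)\backslash B)\big).
\]
As a representation of $SO_8(\A_E)$, the $L^2$-space on the right embeds in $L^2(SO_8(E)\backslash SO_8(\A_E))$.

Let $\Sigma_0$ be an irreducible summand of the pullback of $\Sigma$ to $SO_8(\A_E)$. A non-zero $B$-map out of $\Sigma$ is injective, so it is non-zero on $\Sigma_0$. Hence $m(\Sigma)\le m(\Sigma_0)$. The parameter of $\Sigma_0$ is $\Pi$, so $m(\Sigma_0)\le2$ by (F4).

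Choose an intertwining operator of order dividing $3$ between $\Sigma$ and $\Sigma\circ\theta$. The coefficient of the resulting twisted character in $I_e^{\wt R}$ is the trace of $\theta$ on the multiplicity space of $\Sigma$. This is a sum of one or two cube roots of unity, so it is not zero. By the linear independence of twisted characters, $I_e^{\wt R}\neq0$ for large $S$.

By \eqref{Eq:Stab} for $\wt R$ and Proposition \ref{Prop:Small}, there is an eigensystem $c$ of $G$ with $c_E=e$ and $S_c^G\neq0$. Formula \eqref{Eq:Positive} holds for $c$, since $c_E$ is not decomposable. Its right-hand side is non-zero, so $c=c(\pi)$ for a discrete representation $\pi$.
\end{proof}

\begin{thebibliography}{AGIKMS}

\bibitem[Art]{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61, 2013.

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Annals of Mathematics Studies 120, 1989.

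\bibitem[AG]{AG} H. Atobe and W. T. Gan, \emph{On the local Langlands correspondence and Arthur conjecture for even orthogonal groups}, Represent. Theory 21 (2017).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint.

\bibitem[CG]{CG} G. Chenevier and W. T. Gan, \emph{Triality and functoriality}, preprint.

\bibitem[Clo]{Clo} L. Clozel, \emph{Purity reigns supreme}, Int. Math. Res. Not. (2013).

\bibitem[CM]{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DPW]{DPW} T. Du, Z. Pen and H. Wan, \emph{The triality of the twisted discrete trace formula for $PGSO(8)$}, arXiv:2603.18763.

\bibitem[Gan]{Gan} W. T. Gan, \emph{Triality and adjoint lifting for $GL_3$}, arXiv:2512.08307.

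\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{Twisted composition algebras and Arthur packets for triality $Spin(8)$}, Pure Appl. Math. Q. 18 (2022).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[KS]{KS} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255, 1999.

\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257, 1999.

\bibitem[LS]{LS} J.-P. Labesse and J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory 205 (2019); arXiv:1812.03033.

\bibitem[Lan]{Lan} R. P. Langlands, \emph{Representations of abelian algebraic groups}, Pacific J. Math. 181 (1997).

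\bibitem[Lao]{Lao} J. F. Lao, work on the residual spectrum of the quasi-split $Spin(8)$ attached to a cubic field, as cited in \cite{Seg18}.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2, 1999.

\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progress in Mathematics 316 and 317, 2016.

\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$}, Ann. of Math. 152 (2000).

\bibitem[Seg16]{Seg16} A. Segal, \emph{The degenerate Eisenstein series attached to the Heisenberg parabolic subgroups of quasi-split forms of $Spin_8$}, arXiv:1602.01610.

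\bibitem[Seg18]{Seg18} A. Segal, \emph{The degenerate residual spectrum of quasi-split forms of $Spin_8$ associated to the Heisenberg parabolic subgroup}, arXiv preprint, April 2018.

\bibitem[Shin]{Shin} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).

\bibitem[Tak]{Tak} Y. Takanashi, \emph{Endoscopic description of the local Langlands correspondence for $G_2$}, arXiv:2609.19439.

\bibitem[Xu]{Xu} B. Xu, \emph{On a lifting problem of $L$-packets}, Compos. Math. 152 (2016).

\end{thebibliography}

\end{document}
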